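\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\A}{\boldsymbol{A}}
\newcommand{\B}{\boldsymbol{B}}
\newcommand{\D}{\boldsymbol{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\begin{document}

\title[The Born--Infeld equation with measure data]
{Solvability of the electrostatic Born--Infeld equation with measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}
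\keywords{Born--Infeld equation, light segments, divergence--measure fields, Gauss--Green formula}
\subjclass[2020]{35J93, 35Q60, 35R06, 49N60}

\begin{abstract}
We prove that the minimizer of the electrostatic Born--Infeld energy solves the Born--Infeld equation whenever the charge vanishes on $\HH^{N-1}$-negligible sets. This covers all integrable densities, and the dimension $N-1$ cannot be lowered. In the plane every measure is allowed. We also exclude light segments for densities in $L^{N-1}$, and we show that for $N\geq3$ a dipole admits a solution if and only if its charge does not exceed a finite critical value.
\end{abstract}

\maketitle

\section{Introduction}

In the electrodynamics of Born and Infeld \cite{BI}, the potential generated by a static charge $\rho$ in $\Omega\subseteq\R^N$ is governed by the equation
\begin{equation}\label{BI}
-\Div\frac{\nabla u}{\sqrt{1-|\nabla u|^2}}=\rho .
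\end{equation}
The same equation prescribes the mean curvature of a spacelike graph in Minkowski space (see \cite{BS}). It is formally the Euler--Lagrange equation of
\[
I_\rho(v):=\int_\Omega\Big(1-\sqrt{1-|\nabla v|^2}\Big)\,dx-\int_\Omega v\,d\rho,
\qquad |\nabla v|\leq1 .
\]
The direct method yields a unique minimizer $u_\rho$, both in $\R^N$ and under Dirichlet conditions. However, $u_\rho+\eps\varphi$ may violate the constraint for every $\eps\neq0$, and $u_\rho$ may even have \emph{light segments}, along which its slope is $1$. It is therefore not clear whether $u_\rho$ solves \eqref{BI}. This question was put forward by Bonheure, d'Avenia and Pomponio \cite{BDP}.

The answer is known to be positive for locally bounded charges \cite{BS,BDP}, for radial charges \cite{BDP}, and for densities in $L^q(\R^N)$ with $q>N$ and suitable integrability at infinity \cite{BoIa1,Haa,BoIa2}. The work closest to ours is that of Byeon, Ikoma, Malchiodi and Mari \cite{BIMM}. For $N=2$ they treat measures that are locally in $L^2$ outside a compact $\HH^1$-negligible set (see \cite{MM} for curved spacetimes), while in higher dimension their criteria involve hypotheses on the light segments of $u_\rho$. They construct light segments with $\rho\in L^q$, $q<N-1$, use them to produce measures for which \eqref{BI} fails, and raise the question whether $q>N-1$ rules out light segments. To our knowledge, solvability has remained open for general densities in $L^q$ with $q\leq N$ when $N\geq3$, and for general measures when $N=2$.

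Our aim is to settle these questions. We will prove that, for every measure $\rho$, the minimizer $u=u_\rho$ satisfies
\[
-\Div\frac{\nabla u}{\sqrt{1-|\nabla u|^2}}=\theta\rho,
\qquad 0\leq\theta\leq1,
\]
where $\theta=1$ outside the union $\Lambda_u$ of the light segments, and that
\[
\HH^{N-1}(\Lambda_u)=0
\]
(see Theorems~\ref{t:size} and~\ref{t:EL}). Hence \eqref{BI} holds for integrable densities, for surface charges, for charges of one sign in $\R^N$, and for all measures if $N=2$ (see Corollary~\ref{c:solv}). For $N\geq3$ the dimension $N-1$ is optimal (see Theorem~\ref{t:sharp}). Moreover, there are no light segments if $\rho\in L^{N-1}_\loc$ (see Corollary~\ref{c:nolight}). This answers the question of \cite{BIMM} and includes the limit exponent, which is $q=2$ in the physical dimension.

We then consider the dipole $\rho=a(\delta_p-\delta_q)$ in $\R^N$, $N\geq3$. We show that there is $\kappa_N\in(0,\infty)$ such that \eqref{BI} has a solution vanishing at infinity if and only if
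\[
|a|\leq\kappa_N\,|p-q|^{N-1}
\]
(see Theorem~\ref{t:dipole}). Point charges that are small or far apart were treated in \cite{KM,BDP,BCF}. Existence for arbitrary point charges in $\R^3$ is asserted in \cite{Kie}; a gap was pointed out in \cite{BDP}, and a correction appeared in \cite{Kie2}. Our result shows that the assertion cannot hold without a restriction on the charges.

Our integration by parts formula resembles one in the nonlinear pairing theory of Crasta and De Cicco \cite{CD}. There a divergence--measure field is allowed to depend on the value of the unknown, and a Gauss--Green formula is proved for the composite field $\B(x,u(x))$. Our fields have the form
\[
\B(x,t)=\eta(t-V(x))\,\A(x),
\]
where $V$ is a comparison function. Since our functions are Lipschitz, the formula itself is elementary, and everything depends on the choice of $\A$. When $\A$ is the gradient of the $1$-Lipschitz envelope of $u+\eps\varphi$, it shows that restoring the constraint costs only $o(\eps)$ in energy. When $\A$ is the Born--Infeld field of $V$, it compares the charges contained in $\{u>V\}$. From earlier work we borrow the radial barriers of \cite{BS}, the idea in \cite{BIMM} of adding a dipole along a light segment, and the Lipschitz continuity of the direction of transport rays \cite{EG,CFM}.

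The paper is organized as follows. Section~\ref{s:prel} contains the definitions and the Gauss--Green formula. In Section~\ref{s:ass} we describe the minimum problems and derive the two basic estimates. The main results are stated and proved in Section~\ref{s:main}. In Section~\ref{s:constr} we construct potentials with prescribed light segments, and in Section~\ref{s:dipole} we use one of them to study the dipole.

\section{Preliminaries}\label{s:prel}

Throughout, $N\geq2$, $\Omega\subseteq\R^N$ is open, and $\rho=\rho^+-\rho^-$ is a signed Radon measure in $\Omega$. We write $|E|$ for the Lebesgue measure $\LL^N(E)$ and $\omega_N$ for the volume of the unit ball. The notation $\rho\ll\HH^s$ means that $|\rho|$ vanishes on $\HH^s$-negligible Borel sets.

\subsection{Local minimizers and light segments}
Let $\KK(\Omega)$ be the class of locally Lipschitz functions $v$ with $|\nabla v|\leq1$ a.e.\ in $\Omega$. They are $1$-Lipschitz on convex subsets of $\Omega$. For $v\in\KK(\Omega)$ we set
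\[
\ell_v:=\sqrt{1-|\nabla v|^2},\qquad w_v:=1/\ell_v\in[1,+\infty],\qquad \D_v:=w_v\nabla v .
\]

\begin{definition}
A function $u\in\KK(\Omega)$ is a \emph{local minimizer} with charge $\rho$ if
\begin{equation}\label{f:min}
\int_\Omega(\ell_u-\ell_v)\,dx\geq\int_\Omega(v-u)\,d\rho
\end{equation}
for every $v\in\KK(\Omega)$ such that $v-u$ has compact support. It is a \emph{weak solution} of \eqref{BI} if $w_u\in L^1_\loc(\Omega)$ and $-\Div\D_u=\rho$ in the sense of distributions.
\end{definition}

Both notions are invariant under $(u,\rho)\mapsto(-u,-\rho)$.

A \emph{light segment} of $u$ is a segment $[q,p]\subset\Omega$ such that $u(p)-u(q)=|p-q|>0$. We call $p$ its upper endpoint and $q$ its lower endpoint. The union $\Lambda_u$ of all light segments is $\sigma$-compact, hence a Borel set.

The function $\xi\mapsto\sqrt{1-|\xi|^2}$ is strictly concave on the closed unit ball. In particular, for $u,v\in\KK(\Omega)$,
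\begin{equation}\label{f:conc}
\ell_u-\ell_v\geq\D_u\cdot\nabla(v-u)\qquad\text{a.e.\ in }\{|\nabla u|<1\}.
\end{equation}
At points where $|\nabla u|<1$ and $\nabla v=\nabla u+\eps\nabla\varphi$ we also have
\begin{equation}\label{f:quot}
\frac{\ell_u-\ell_v}{\eps}=\frac{2\nabla u\cdot\nabla\varphi+\eps|\nabla\varphi|^2}{\ell_u+\ell_v}.
\end{equation}
For $\varphi$ Lipschitz and $0<\eps\leq1$, this quotient is bounded in modulus by $C(\varphi)\,w_u$, and it tends to $\D_u\cdot\nabla\varphi$ as $\eps\to0$.

\subsection{Divergence--measure fields}
The next lemma is the Gauss--Green formula for the composite field $\eta(u-V)\A$. For bounded fields and $BV$ functions, formulas of this kind are proved in \cite{CD}. We need unbounded fields but only Lipschitz functions, so we give the proof.

\begin{lemma}\label{l:GG}
Let $U$ be open, and let $\A\in L^1_\loc(U;\R^N)$ be such that $\Div\A$ is a Radon measure. Let $u,V$ be locally Lipschitz in $U$ and let $\eta\colon\R\to\R$ be Lipschitz and piecewise $C^1$. If $\eta(u-V)$ has compact support in $U$, then
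\[
\int_U\eta(u-V)\,d\Div\A+\int_U\eta'(u-V)\,\A\cdot\nabla(u-V)\,dx=0 .
\]
\end{lemma}

\begin{proof}
The mollifications of $\zeta:=\eta(u-V)$ are admissible test functions for $\Div\A$. They converge uniformly to $\zeta$, and their gradients are equibounded and converge a.e.\ to $\nabla\zeta=\eta'(u-V)\nabla(u-V)$. The claim follows by dominated convergence.
\end{proof}

By \eqref{f:conc} and Lemma~\ref{l:GG} with $\eta(t)=t$, every weak solution is a local minimizer.

\section{Assumptions on the data and preliminary results}\label{s:ass}

\subsection{The minimum problems}
Our main theorems are local. We will apply them to the following two problems.

\begin{itemize}
\item[(P1)] $\Omega=\R^N$ with $N\geq3$, and $\rho$ is the sum of a finite measure and a function in $L^{2N/(N+2)}$. The admissible functions are those $v\in\KK(\R^N)\cap L^{2N/(N-2)}$ with $\nabla v\in L^2$. They vanish at infinity.
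\item[(P2)] $\Omega$ is bounded, $\rho$ is a finite measure, and $\psi\in C(\overline\Omega)\cap C^1(\Omega)$ satisfies $|\nabla\psi|<1$ in $\Omega$. The admissible functions are those $v\in\KK(\Omega)\cap C(\overline\Omega)$ with $v=\psi$ on $\partial\Omega$.
\end{itemize}

In both cases the direct method shows that $I_\rho$ has a unique minimizer $u_\rho$ (see \cite{BDP,BIMM}), which is clearly a local minimizer. The following lemma is also known from these papers.

\begin{lemma}\label{l:w}
In (P1) and (P2) we have $w_{u_\rho}\in L^1_\loc(\Omega)$.
\end{lemma}

\begin{proof}
Set $\psi:=0$ in (P1). Let $u:=u_\rho$, $u_t:=u+t(\psi-u)$ and $q_t:=(\ell_{u_t}-\ell_u)/t$ for $0<t\leq1$. Minimality gives $\int q_t\,dx\leq\int(u-\psi)\,d\rho$. By concavity $q_t$ increases as $t\downarrow0$, and $q_1\in L^1(\Omega)$. Hence $\lim_{t\downarrow0}q_t$ is integrable. This limit is $+\infty$ where $|\nabla u|=1$. Elsewhere it equals $\D_u\cdot\nabla(u-\psi)$, which is at least $(1-|\nabla\psi|)w_u-1$.
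\end{proof}

\begin{lemma}\label{l:uniq}
Two local minimizers $u_1,u_2$ in $\R^N$ that have the same charge and vanish at infinity coincide.
\end{lemma}

\begin{proof}
For $c>0$ the function $\zeta:=(u_1-u_2-c)^+$ has compact support. We write \eqref{f:min} for $u_1$ with $v=u_1-\zeta/2$ and for $u_2$ with $v=u_2+\zeta/2$. Adding up,
\[
\int_{\{\zeta>0\}}\big(\ell_{u_1}+\ell_{u_2}-2\ell_{(u_1+u_2)/2}\big)\,dx\geq0 .
\]
Strict concavity gives $\nabla\zeta=0$, so that $\zeta=0$. Thus $u_1\leq u_2$, and the roles can be exchanged.
\end{proof}

\subsection{Comparison of charges}

\begin{proposition}\label{p:comp}
Let $u$ be a local minimizer with charge $\rho$, and let $V$ be a weak solution with charge $\rho_V$ in an open set $U\subseteq\Omega$. If $E:=\{x\in U:u(x)>V(x)\}\Subset U$, then
\[
\rho_V(E)\leq\rho(E).
\]
\end{proposition}

\begin{proof}
For $\delta>0$ let $\zeta:=\min\{(u-V)^+,\delta\}$, extended by $0$ outside $U$. The gradient of $u-\zeta$ equals $\nabla V$ a.e.\ in $E_\delta:=\{0<u-V<\delta\}$, and $\nabla u$ a.e.\ elsewhere. Hence $u-\zeta\in\KK(\Omega)$. By \eqref{f:min}, \eqref{f:conc} and Lemma~\ref{l:GG} with $\A=\D_V$,
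\[
\int\zeta\,d\rho\geq\int_{E_\delta}(\ell_V-\ell_u)\,dx
\geq\int_{E_\delta}\D_V\cdot\nabla(u-V)\,dx=\int\zeta\,d\rho_V .
\]
It remains to divide by $\delta$ and let $\delta\to0$.
\end{proof}

\subsection{Variations by Lipschitz envelopes}
The following proposition provides admissible substitutes for the variations $u+\eps\varphi$. Minimality plays no role in it.

\begin{proposition}\label{p:env}
Let $u\in\KK(\Omega)$ with $w_u\in L^1_\loc(\Omega)$, let $B\Subset\Omega$ be an open ball, and let $\varphi\in C_c^\infty(B)$, $\varphi\geq0$. For $0<\eps\leq1$ define
\begin{equation}\label{f:env}
v_\eps(x):=\min_{y\in\overline B}\big\{u(y)+\eps\varphi(y)+|x-y|\big\},\qquad x\in\overline B,
\end{equation}
and $v_\eps:=u$ in $\Omega\setminus\overline B$. Then $v_\eps\in\KK(\Omega)$ and $u\leq v_\eps\leq u+\eps\varphi$. Moreover, as $\eps\to0$,
\begin{itemize}
\item[(a)] $(v_\eps-u)/\eps\to\varphi$ at every point of $\Omega\setminus\Lambda_u$;
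\item[(b)] $\displaystyle\frac1\eps\int_\Omega(\ell_u-\ell_{v_\eps})\,dx\to\int_\Omega\D_u\cdot\nabla\varphi\,dx$.
\end{itemize}
\end{proposition}

\begin{proof}
The function $v_\eps$ is $1$-Lipschitz in $\overline B$. The choice $y=x$ gives $v_\eps\leq u+\eps\varphi$, while $v_\eps\geq u$ because $\varphi\geq0$ and $u$ is $1$-Lipschitz in $\overline B$. So $v_\eps=u$ outside the support of $\varphi$, and $v_\eps\in\KK(\Omega)$. We may assume that $M:=\|\nabla\varphi\|_\infty>0$.

\smallskip
STEP 1. We prove (a). Let $x\in B\setminus\Lambda_u$ and let $y_\eps$ realize the minimum in \eqref{f:env}. Then
\[
0\leq u(y_\eps)-u(x)+|x-y_\eps|=v_\eps(x)-u(x)-\eps\varphi(y_\eps)\leq\eps\varphi(x).
\]
Every limit point $y$ of $y_\eps$ therefore satisfies $u(x)-u(y)=|x-y|$. Since $x\notin\Lambda_u$, this forces $y_\eps\to x$. The first inequality above gives $\varphi(y_\eps)\leq(v_\eps(x)-u(x))/\eps\leq\varphi(x)$, and (a) follows.

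\smallskip
STEP 2. Let $h:=u+\eps\varphi-v_\eps$ and $U_\eps:=\{h>0\}$, an open set with $U_\eps\Subset B$. We claim that $|\nabla v_\eps|=1$ a.e.\ in $U_\eps$, that $\Delta v_\eps$ is a Radon measure in $U_\eps$, and that
\begin{equation}\label{f:lap}
h\,\Delta v_\eps\leq3NM\eps\,\LL^N\qquad\text{in }U_\eps .
\end{equation}
Let $x\in U_\eps$ and let $y$ realize the minimum in \eqref{f:env}. Then
\begin{equation}\label{f:far}
0<h(x)=u(x)-u(y)-|x-y|+\eps\big(\varphi(x)-\varphi(y)\big)\leq\eps M|x-y| .
\end{equation}
In particular $y\neq x$. Since $v_\eps$ decreases with slope $1$ from $x$ to $y$, we have $|\nabla v_\eps(x)|=1$ whenever the gradient exists.

Now fix $x_0\in U_\eps$ and set $d_0:=h(x_0)/(\eps M)$. Choose a ball $B'\subset U_\eps$ centered at $x_0$, of radius less than $d_0/8$, on which $\frac34h(x_0)<h<\frac54h(x_0)$. By \eqref{f:far}, the minimum points $y$ associated with points of $B'$ satisfy $\dist(y,B')\geq d_0/2$. For such $y$ the function $x\mapsto|x-y|-|x|^2/d_0$ is concave in $B'$. Taking the infimum, we see that $v_\eps-|x|^2/d_0$ is concave in $B'$. Hence $\Delta v_\eps$ is a measure in $B'$ with $\Delta v_\eps\leq(2N/d_0)\LL^N$, and \eqref{f:lap} follows.

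\smallskip
STEP 3. We claim that, with $k:=7NM\eps$,
\begin{equation}\label{f:small}
|U_\eps|\leq\sqrt k\int_{U_\eps}w_u\,dx,
\qquad
\int_{U_\eps}\ell_u\,dx\leq k\int_{U_\eps}w_u\,dx .
\end{equation}
We may suppose that $U_\eps\neq\emptyset$. Apply Lemma~\ref{l:GG} in $U_\eps$ with $\A=\nabla v_\eps$, $V=v_\eps-\eps\varphi$ and $\eta(t)=(t-\delta)^+$, $\delta>0$. Since $0\leq(h-\delta)^+\leq h$, from \eqref{f:lap} we get
\[
-\int_{\{h>\delta\}}\nabla v_\eps\cdot\nabla h\,dx=\int_{U_\eps}(h-\delta)^+\,d\Delta v_\eps\leq3NM\eps\,|U_\eps| .
\]
On the other hand, a.e.\ in $U_\eps$,
\[
-\nabla v_\eps\cdot\nabla h=1-\nabla v_\eps\cdot(\nabla u+\eps\nabla\varphi)
\geq1-|\nabla u|-\eps M\geq\tfrac12\ell_u^2-\eps M .
\]
Letting $\delta\to0$ we find $\int_{U_\eps}\ell_u^2\,dx\leq k|U_\eps|$. The Cauchy--Schwarz inequality then gives
\[
\int_{U_\eps}\ell_u\,dx\leq\sqrt k\,|U_\eps|,
\qquad
|U_\eps|^2\leq\int_{U_\eps}\ell_u\,dx\int_{U_\eps}w_u\,dx,
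\]
and these two inequalities imply \eqref{f:small}.

\smallskip
STEP 4. We prove (b). Since $w_u\in L^1(B)$, the first inequality in \eqref{f:small} gives $|U_\eps|\to0$, whence $\int_{U_\eps}w_u\,dx\to0$. As $\ell_{v_\eps}=0$ a.e.\ in $U_\eps$, the second one gives
\[
0\leq\frac1\eps\int_{U_\eps}(\ell_u-\ell_{v_\eps})\,dx\leq7NM\int_{U_\eps}w_u\,dx\to0 .
\]
Almost everywhere in $B\setminus U_\eps$ we have $\nabla v_\eps=\nabla u+\eps\nabla\varphi$, so \eqref{f:quot} applies. Therefore $\eps^{-1}(\ell_u-\ell_{v_\eps})\chi_{B\setminus U_\eps}$ is dominated by $C(\varphi)w_u$ and converges in measure on $B$ to $\D_u\cdot\nabla\varphi$. This proves (b).
\end{proof}

\section{Main results}\label{s:main}

We first state three local theorems and their consequences for (P1) and (P2). All proofs are given afterwards.

\begin{theorem}[Size of the light set]\label{t:size}
Let $u\in\KK(\Omega)$ with $w_u\in L^1_\loc(\Omega)$. Then $\HH^{N-1}(\Lambda_u)=0$. In particular, if $N=2$ then $u$ has no light segments.
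\end{theorem}

\begin{theorem}[Euler--Lagrange equation]\label{t:EL}
Let $u$ be a local minimizer with charge $\rho$ such that $w_u\in L^1_\loc(\Omega)$. Then there is a Borel function $\theta\colon\Omega\to[0,1]$, equal to $1$ in $\Omega\setminus\Lambda_u$, such that
\[
-\Div\D_u=\theta\rho\qquad\text{in }\Omega .
\]
\end{theorem}

\begin{theorem}[Endpoints of light segments]\label{t:end}
Let $u$ be a local minimizer with charge $\rho$. If $\rho^+$ has a density in $L^{N-1}$ in a neighborhood of $p\in\Omega$, then every light segment with upper endpoint $p$ extends to a light segment beyond $p$. The same holds for $\rho^-$ and lower endpoints.
\end{theorem}

\begin{corollary}[Solvability]\label{c:solv}
The minimizer $u_\rho$ is a weak solution of \eqref{BI} in each of the following cases:
\begin{itemize}
\item[(i)] in (P2), if $N=2$;
\item[(ii)] in (P2), if $\rho\ll\HH^{N-1}$;
\item[(iii)] in (P1), if $\rho^+\ll\HH^{N-1}$ or $\rho^-\ll\HH^{N-1}$.
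\end{itemize}
\end{corollary}

\begin{corollary}[Absence of light segments]\label{c:nolight}
The minimizer $u_\rho$ has no light segments in (P2) if $\rho\in L^{N-1}_\loc(\Omega)$, and in (P1) if at least one of $\rho^+$, $\rho^-$ belongs to $L^{N-1}_\loc(\R^N)$.
\end{corollary}

\begin{remark}
For bounded $\rho$, Theorem~\ref{t:end} is the anti-peeling theorem of Bartnik and Simon \cite[Theorem 3.2]{BS}. The examples of \cite{BIMM} show that the exponent $N-1$ cannot be lowered. The measure $\theta\rho$ in Theorem~\ref{t:EL} plays a role similar to that of the reduced measures of \cite{BMP} for semilinear equations.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{t:size}]
Fix $x_0$ and $l>0$ with $\overline B_{10l}(x_0)\subset\Omega$, and consider the compact set
\[
S:=\big\{(x,e):\ |x-x_0|\leq l,\ |e|=1,\ u(x+te)=u(x)+t\ \text{for }|t|\leq2l\big\}.
\]
Let $\Gamma$ be the union of the whole lines $x+\R e$ with $(x,e)\in S$. Every light segment is contained in such a set $\Gamma$, for some rational $x_0$ and $l$. So it is enough to show that $\HH^{N-1}(\Gamma)=0$.

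\smallskip
STEP 1. Let $(x,e)\in S$ and $z=x+te$ with $|t|\leq l$. For $|b|\leq6l$ we have
\[
u(z+le)-|le-b|\leq u(z+b)\leq u(z-le)+|le+b| .
\]
Since $|le\pm b|\leq l\pm e\cdot b+|b|^2/(2l)$, we obtain
\begin{equation}\label{f:quad}
|u(z+b)-u(z)-e\cdot b|\leq\frac{|b|^2}{2l}.
\end{equation}
In particular $\nabla u(z)=e$. As $w_u<\infty$ a.e., the compact set $Z$ of all these points $z$ is Lebesgue negligible.

Let $z'\in Z$ be associated in the same way with $(x',e')\in S$, and suppose that $|z-z'|\leq2r$ with $0<r<l$. For $|b|=r$ we use \eqref{f:quad} at $z$ with increment $b$, and at $z'$ with increments $z-z'$ and $z-z'+b$. This gives $|(e-e')\cdot b|\leq7r^2/l$, that is,
\begin{equation}\label{f:dir}
|e-e'|\leq7r/l .
\end{equation}

\smallskip
STEP 2. For $(x,e)\in S$ and $0<r<l$ consider the tube
\[
T_r(x,e):=\{x+te+y:\ |t|<l,\ y\perp e,\ |y|<r\}.
\]
By \eqref{f:quad}, $u(x+le+y)-u(x-le+y)\geq2l-r^2/l$ for $y\perp e$, $|y|<r$. Since $\ell_u^2\leq2(1-e\cdot\nabla u)$, the mean value of $\ell_u^2$ on the tube is at most $r^2/l^2$. By Jensen's inequality the mean value of $w_u$ is at least $l/r$, so that
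\[
\int_{T_r(x,e)}w_u\,dx\geq2\omega_{N-1}\,l^2\,r^{N-2}.
\]
Choose a maximal family of pairwise disjoint tubes of radius $r$, and let $m(r)$ be its cardinality. The tubes lie in the $r$-neighborhood of $Z$, whose measure tends to $0$. Since $w_u$ is locally integrable, it follows that
\begin{equation}\label{f:count}
m(r)\,r^{N-2}\to0\qquad\text{as }r\to0 .
\end{equation}

\smallskip
STEP 3. Fix $R>0$. For each $(x',e')\in S$, the tube $T_r(x',e')$ meets a tube $T_r(x,e)$ of the family. Their axes then contain points $z',z$ with $|z-z'|\leq2r$. By \eqref{f:dir}, the set $(x'+\R e')\cap B_R(x_0)$ lies within distance $Cr$ of the line $x+\R e$, where $C=C(R,l)$. Hence $\Gamma\cap B_R(x_0)$ can be covered by $C\,m(r)/r$ balls of radius $Cr$, for a larger $C$. By \eqref{f:count}, $\HH^{N-1}(\Gamma\cap B_R(x_0))=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:EL}]
Write $\Lambda:=\Lambda_u$, and let $\varphi$ and $v_\eps$ be as in Proposition~\ref{p:env}. Since $0\leq(v_\eps-u)/\eps\leq\varphi$, inequality \eqref{f:min} yields
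\[
\frac1\eps\int_\Omega(\ell_u-\ell_{v_\eps})\,dx
\geq\int_{\Omega\setminus\Lambda}\frac{v_\eps-u}{\eps}\,d\rho-\int_\Lambda\varphi\,d\rho^- .
\]
We pass to the limit by Proposition~\ref{p:env} and dominated convergence, and then repeat the argument for $(-u,-\rho)$. The result is
\[
-\int_\Lambda\varphi\,d\rho^-\leq\int_\Omega\D_u\cdot\nabla\varphi\,dx-\int_{\Omega\setminus\Lambda}\varphi\,d\rho\leq\int_\Lambda\varphi\,d\rho^+ .
\]
By a partition of unity this holds for all non-negative $\varphi\in C_c^\infty(\Omega)$. Thus $-\Div\D_u$ is a Radon measure, it coincides with $\rho$ on $\Omega\setminus\Lambda$, and it lies between $-\rho^-$ and $\rho^+$. The conclusion follows from the Hahn decomposition of $\rho$ and the Radon--Nikod\'ym theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:end}]
Suppose by contradiction that a light segment with upper endpoint $p$ cannot be extended beyond $p$. Place the origin at a point of the segment close to $p$. After a rotation and the addition of a constant, we may assume that $p=le_1$, that $u(te_1)=t$ for $|t|\leq l$, and that $\rho^+=f\LL^N$ with $f\in L^{N-1}$ in $B_{2l}\Subset\Omega$. Below, $c$ and $C$ are positive constants depending only on $N$ and $l$.

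We have $u\leq|x|$ in $\overline B_{2l}$. If $u(x)=|x|$, then $|x|+l=u(x)-u(-le_1)\leq|x+le_1|$, so $x=te_1$ with $t\geq0$. By our assumption $t\leq l$. Hence
\begin{equation}\label{f:contact}
\{x\in\overline B_{2l}:u(x)=|x|\}=[0,p].
\end{equation}

For $\lambda\geq1$ we use the radial barrier of \cite{BS},
\[
V(x):=\int_0^{|x|}\frac{k(s)}{\sqrt{1+k(s)^2}}\,ds,
\qquad k(s):=\lambda\big(s^{1-N}-(3l)^{-N}s\big).
\]
Since $\D_V=k(|x|)\,x/|x|$, the function $V$ is a weak solution in $B_{2l}$ with charge
\[
\rho_V=N(3l)^{-N}\lambda\,\LL^N-N\omega_N\lambda\,\delta_0 .
\]
We have $k\geq c\lambda$ in $(0,2l]$ and $k\leq C\lambda$ in $[l/8,2l]$. Moreover, $1-k/\sqrt{1+k^2}$ lies between $\frac12(1+k^2)^{-1}$ and $(1+k^2)^{-1}$. Therefore
\begin{equation}\label{f:gap}
|x|-V\leq C\lambda^{-2}\ \text{ in }\overline B_{2l},
\qquad
|x|-V\geq c\lambda^{-2}\ \text{ in }\overline B_{2l}\setminus B_{l/4}.
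\end{equation}

Let $E_\lambda:=\{x\in B_{2l}:u>V\}$. By \eqref{f:contact} and \eqref{f:gap}, this set is contained in any given neighborhood of $[0,p]$ when $\lambda$ is large. In particular $E_\lambda\Subset B_{2l}$ for large $\lambda$, and $|E_\lambda|\to0$. Since $0\notin E_\lambda$, Proposition~\ref{p:comp} gives $c\lambda|E_\lambda|\leq\int_{E_\lambda}f\,dx$. By H\"older's inequality,
\begin{equation}\label{f:upper}
\lambda^{N-1}|E_\lambda|\leq C\int_{E_\lambda}f^{N-1}\,dx\to0\qquad\text{as }\lambda\to\infty .
\end{equation}
On the other hand, if $x=(t,y)$ with $l/4\leq t\leq l/2$ and $|y|\leq l$, then
\[
|x|-u(x)\leq|x|+|x-p|-l\leq3|y|^2/l .
\]
By \eqref{f:gap}, such a point belongs to $E_\lambda$ as soon as $|y|<c/\lambda$. Hence $|E_\lambda|\geq c\lambda^{1-N}$, in contradiction with \eqref{f:upper}. The statement for $\rho^-$ follows by changing signs.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:solv}]
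By Lemma~\ref{l:w}, Theorems~\ref{t:size} and~\ref{t:EL} apply to $u:=u_\rho$. This proves (i) and (ii).

In case (iii) we may assume that $\rho^+\ll\HH^{N-1}$. Then $\rho^+(\Lambda_u)=0$, so that $\theta\rho-\rho=(1-\theta)\rho^-$. For $R>0$ the function $\zeta:=(u-|x|+R)^+$ has compact support, and $u-\zeta=\min\{u,|x|-R\}\in\KK(\R^N)$. We use \eqref{f:min} with $v=u-\eps\zeta$, divide by $\eps$ and let $\eps\to0$. By Lemma~\ref{l:GG} and \eqref{f:quot},
\[
\int\zeta\,\theta\,d\rho=\int\D_u\cdot\nabla\zeta\,dx\leq\int\zeta\,d\rho .
\]
Thus $\int\zeta(1-\theta)\,d\rho^-\leq0$ for every $R$. Hence $(1-\theta)\rho^-=0$, that is, $\theta\rho=\rho$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:nolight}]
In (P1) the function $u_\rho$ is bounded, so every light segment is contained in a maximal one of finite length. Theorem~\ref{t:end} is contradicted at one of its endpoints. In (P2), Theorem~\ref{t:end} shows that a light segment extends to an open segment $(q,p)\subset\Omega$ with $p,q\in\partial\Omega$. Then $\psi(p)-\psi(q)=|p-q|$, which is impossible because $|\nabla\psi|<1$ in $\Omega$.
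\end{proof}

\section{Constructions with light segments}\label{s:constr}

From now on $N\geq3$, and we write $x=(t,y)\in\R\times\R^{N-1}$. The next lemma extends to irregular cross-sections a type of example introduced in \cite{BIMM}.

\begin{lemma}\label{l:V}
Let $K\subset\R^{N-1}$ be a nonempty compact set with $\dist(\cdot,K)^{-1}\in L^1_\loc(\R^{N-1})$. Then there is a compactly supported weak solution $V$ in $\R^N$ whose charge $\rho_V$ is a finite measure with $\rho_V\ll\HH^{N-1}$, and such that
\[
V(t,y)=1+t\qquad\text{for }(t,y)\in[-1,0]\times K .
\]
\end{lemma}

\begin{proof}
Let $d$ be a regularized distance from $K$ (see \cite[Chapter VI, Theorem 2]{St}). It is comparable to $\dist(\cdot,K)$ and smooth outside $K$, where $|\nabla d|\leq c_0$ and $|\nabla^2d|\leq c_0/d$. Set $R:=8c_0$ and
\[
g(t):=(1-|t|)^+,\qquad
\beta(y):=\big[(1-d(y)^2/R^2)^+\big]^2,\qquad
V(t,y):=g(t)\beta(y).
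\]
Then $V$ is Lipschitz, has the required values on $[-1,0]\times K$, and vanishes outside $\{|t|<1,\ d<R\}$.

In the region $\{0<|t|<1,\ 0<d<R\}$ we have $1-\beta^2\geq d^2/R^2$, $|\nabla\beta|\leq d/(2R)$ and $|\nabla^2\beta|\leq C$. Hence
\[
1-|\nabla V|^2=1-\beta^2-g^2|\nabla\beta|^2\geq\frac{3d^2}{4R^2},
\qquad
|\partial_t\ell_V^2|\leq Cd^2,\qquad|\nabla_y\ell_V^2|\leq Cd .
\]
Since $K$ is $\LL^{N-1}$-negligible, it follows that $V\in\KK(\R^N)$ and $w_V\in L^1_\loc$.

Write $\D_V=(D_1,\D')$, where $D_1=g'\beta/\ell_V$ and $\D'=g\nabla\beta/\ell_V$. For $y\notin K$, the function $D_1(\cdot,y)$ has jumps of size at most $C/d$ at $t=-1,0,1$, and $|\partial_tD_1|\leq C/d$ elsewhere. Thus $\partial_tD_1$ is the sum of an integrable function and of a finite measure with an $\HH^{N-1}$-density on three hyperplanes.

The field $\D'$ is bounded, and it is locally Lipschitz in $y$ outside $K$, with $|\nabla_y\D'|\leq C/d$. Let us multiply it by a cut-off function of $d$ that vanishes for $d<r/2$ and equals $1$ for $d>r$. The resulting error in $\Div_y\D'$ has $L^1$-norm at most
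\[
\frac Cr\,\LL^{N-1}(\{d<r\})\leq C\int_{\{d<r\}}\frac{dy}{d},
\]
which tends to $0$ with $r$. Hence $\Div_y\D'\in L^1(\R^N)$, and the proof is complete.
\end{proof}

\begin{theorem}[Optimality of the dimension]\label{t:sharp}
Let $N\geq3$ and $0<s<N-1$. There is a compactly supported finite measure $\rho\ll\HH^s$ such that \eqref{BI} has no weak solution in $\R^N$ vanishing at infinity.
\end{theorem}

\begin{proof}
Choose $\gamma\in(0,N-2)$ with $\gamma+1\geq s$. Let $K\subset\R^{N-1}$ be a compact Ahlfors $\gamma$-regular set, for instance a self-similar Cantor set, and let $\mu$ be the restriction of $\HH^\gamma$ to $K$. The $r$-neighborhood of $K$ has measure at most $Cr^{N-1-\gamma}$ for $r\leq1$, so Lemma~\ref{l:V} applies. Define
\[
\sigma:=\big(\chi_{(-1/2,0)}-\chi_{(-1,-1/2)}\big)\LL^1\otimes\mu,
\qquad\rho:=\rho_V+\sigma .
\]
Since $|\sigma|(B_r(x))\leq Cr^{\gamma+1}$, we have $\rho\ll\HH^s$. For every $v\in\KK(\R^N)$,
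\[
\int v\,d\sigma=\int_K\int_{-1}^{-1/2}\big[v(t+\tfrac12,y)-v(t,y)\big]\,dt\,d\mu(y)
\leq\frac{\mu(K)}4=\int V\,d\sigma .
\]
Therefore $V$, which is a local minimizer with charge $\rho_V$, is also a local minimizer with charge $\rho$. By Lemma~\ref{l:uniq}, a weak solution with charge $\rho$ vanishing at infinity would coincide with $V$. But $-\Div\D_V=\rho_V\neq\rho$.
\end{proof}

\section{The dipole}\label{s:dipole}

Let $p\neq q$ be points of $\R^N$. For $a\geq0$ we denote by $u_a$ the minimizer in (P1) with charge $a(\delta_p-\delta_q)$. By Lemma~\ref{l:uniq}, it is the only possible weak solution with this charge that vanishes at infinity.

\begin{theorem}[Critical charge]\label{t:dipole}
Let $N\geq3$. There is $\kappa_N\in(0,\infty)$, depending only on $N$, such that the following holds with $a_*:=\kappa_N|p-q|^{N-1}$.
\begin{itemize}
\item[(i)] If $a<a_*$, then $u_a$ is a weak solution without light segments.
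\item[(ii)] If $a\geq a_*$, then $u_a=u_{a_*}$, $\Lambda_{u_a}=[q,p]$ and
\[
-\Div\D_{u_a}=a_*(\delta_p-\delta_q).
\]
\end{itemize}
In particular, for $a>a_*$ there is no weak solution vanishing at infinity.
\end{theorem}

\begin{proof}
The rescaling $u\mapsto\lambda u(\cdot/\lambda)$ multiplies distances by $\lambda$ and point charges by $\lambda^{N-1}$. So we may assume that $q=-e_1$ and $p=0$. Let
\[
J:=\{a\geq0:\ u_a(p)-u_a(q)=1\}.
\]

STEP 1. We show that $J\neq\emptyset$. Since $N\geq3$, Lemma~\ref{l:V} applies with $K=\{0\}$, and it gives a function $V$ with $V(p)-V(q)=1$. If $a\notin J$, we can choose $c\neq0$ such that
\[
(u_a-V)(p)<c<(u_a-V)(q).
\]
Recall that $u_a-V$ vanishes at infinity. If $c>0$, the set $E:=\{u_a>V+c\}$ is bounded and contains $q$ but not $p$, so Proposition~\ref{p:comp} gives $\rho_V(E)\leq-a$. If $c<0$, the set $E:=\{u_a<V+c\}$ is bounded and contains $p$ but not $q$. The same proposition, applied to $-u_a$ and $-V-c$, gives $\rho_V(E)\geq a$. In both cases
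\begin{equation}\label{f:bound}
a\leq|\rho_V|(\R^N).
\end{equation}
Hence all larger values of $a$ belong to $J$.

\smallskip
STEP 2. Let $a\in J$ and $b\geq a$. Every $v\in\KK(\R^N)$ satisfies $v(p)-v(q)\leq u_a(p)-u_a(q)$. Thus $u_a$ is a local minimizer also with charge $b(\delta_p-\delta_q)$, and $u_b=u_a$ by Lemma~\ref{l:uniq}. So $J$ is a half-line, and the functions $u_a$, $a\in J$, all coincide with a single function $\bar u$.

By Theorem~\ref{t:EL}, $-\Div\D_{\bar u}=a'\delta_p-a''\delta_q$, where $0\leq a',a''\leq a$ for every $a\in J$. By uniqueness, $\bar u$ is odd under the reflection that exchanges $p$ and $q$. Hence $a'=a''=:a_*$. Now $\bar u$ is a weak solution with charge $a_*(\delta_p-\delta_q)$, so $\bar u=u_{a_*}$ and $a_*\in J$. We conclude that $J=[a_*,\infty)$. Moreover $a_*>0$, because $u_0=0$.

\smallskip
STEP 3. Every light segment of $u_a$ lies in a maximal one of finite length. By Theorem~\ref{t:end}, the latter has upper endpoint $p$ and lower endpoint $q$. Therefore $\Lambda_{u_a}=[q,p]$ if $a\in J$, and $\Lambda_{u_a}=\emptyset$ otherwise. In the second case $u_a$ is a weak solution by Theorem~\ref{t:EL}.
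\end{proof}

\begin{remark}
The obstruction does not depend on the integrability required of weak solutions. Let $u\in C^2(\R^N\setminus\{p,q\})$ vanish at infinity and satisfy $|\nabla u|<1$ and $\Div\D_u=0$. Suppose that the outward fluxes of $-\D_u$ through small spheres around $p$ and $q$ are $a$ and $-a$. Then $u$ extends to a $1$-Lipschitz function with $u(p)-u(q)<|p-q|$, so we can choose $c$ as in Step~1. For small $\delta$, the function $\zeta$ in the proof of Proposition~\ref{p:comp} is constant near $p$ and near $q$. Hence the instance of \eqref{f:min} used there follows from \eqref{f:conc} and the classical divergence theorem. We obtain \eqref{f:bound} again, which after rescaling reads $a\leq|\rho_V|(\R^N)\,|p-q|^{N-1}$.
\end{remark}

\end{document}
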